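\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\spec}{spec}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\fA}{\mathfrak A}

\begin{document}

\title{Absence of phase separation in the ground state\\
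of the attractive Hubbard model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the attractive Hubbard model on $\mathbb Z^d$ does not phase
separate at zero temperature. In every dimension and for every strength of the
attraction, the ground state energy density is a strictly convex function of
the particle density. Equivalently, the magnetization curve of the half-filled
repulsive Hubbard model has no jumps. We also show that on an arbitrary finite
graph the ground state energy is convex in the number of pairs. Both results
rest on a zero-freeness property of the overlap of the many-body state with BCS
states, regarded as a polynomial in the pair wave function.
\end{abstract}

\section{Introduction}

We study spin-$\frac12$ fermions on a lattice which attract each other when
they occupy the same site. This is the standard lattice model for the crossover
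from a BCS superconductor to a Bose gas of pairs \cite{MRR}. The attraction
binds particles into pairs, and one may ask whether it can also make the pairs
collect into a dense phase that coexists with a more dilute one. Such a phase
separation shows up as an affine piece of the ground state energy density, or
as a jump of the density as a function of the chemical potential. After a
particle-hole transformation it becomes a jump in the magnetization curve of
the half-filled repulsive model.

The general expectation is that this does not occur. It is supported by
simulations \cite{MSD} and by the exact diagonalization of small clusters
\cite{EAH}. On the other hand, approximations that suppress the pairing order
do produce first order transitions \cite{LGK,CCG}. In one dimension the
question can be studied with the Bethe ansatz \cite{LW,Tak}. In higher
dimensions, Lieb's theorems \cite{Lieb} give uniqueness and the total spin of
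finite volume ground states, and Kubo and Kishi \cite{KK} bounded the spin
susceptibility of the attractive model. Neither result controls the
compressibility. An argument for two dimensions and positive temperature was
proposed in \cite{Su}, and the restriction of the model to quasi-free states
was analyzed in \cite{BLS}. To our knowledge the question has remained open for
the exact ground state in dimensions $d\ge2$.

We settle it for all dimensions, couplings and densities. If $E(N)$ is the
ground state energy of $N$ particles of each spin, we first show that
\[
 E(N+1)+E(N-1)\ge 2E(N)
\]
on every finite graph and in every external potential. This inequality does not
by itself exclude phase separation, since an affine piece is convex as well. Our
main result is that on $\mathbb Z^d$ the convexity is strict in the
thermodynamic limit.

A related repulsion of pairs appears in the treatment of the dilute gas by Br\"aunlich, Hainzl
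and Seiringer \cite{BHS}, which builds on \cite{HS}. There the state is
described by its pair wave function $\alpha$, viewed as an operator on the
one-particle space. The pairs then behave like bosons, and the Pauli principle
makes them repel through a term of second order in $\alpha\overline\alpha$. The
state in \cite{BHS} is quasi-free and $\alpha$ is small. Here we
test the exact many-body
state against the BCS states of all pair wave functions. The result is a
polynomial in the matrix $\alpha$. In this language the repulsion of pairs is
expressed by the absence of zeros in a matrix half-plane, and we show that the
imaginary time evolution preserves this property.

The use of zero-free regions goes back to the Lee--Yang theorem and its
relatives \cite{As,HL}. For scalar variables, their preservation under the
exclusion process was proved in \cite{BBL}, and matrix half-planes appear in
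\cite{JT}. Our Lemma~\ref{lem:stable} is a variant of the interlacing argument
of Marcus, Spielman and Srivastava \cite{MSS}, in the form for random rank-one
perturbations due to Hall, Puder and Sawin \cite{HPS}. We also use Lieb's
representation of states by matrices \cite{Lieb}, the pseudospin symmetry
\cite{YZ}, and an extension to all distances of the moment sum rules of Harris
and Lange \cite{HaL}.

\section{Main Results}

Let $\Lambda$ be a finite set, let $c_{x\sigma}$ with $x\in\Lambda$,
$\sigma\in\{\up,\dn\}$ be fermionic annihilation operators, and let
$n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}$ and $N_\sigma=\sum_xn_{x\sigma}$. We
denote by $\cH_N$ the subspace on which $N_\up=N_\dn=N$. For
$u\in\mathbb C^\Lambda$ we write $c^*_\sigma(u)=\sum_xu_xc^*_{x\sigma}$ and
\[
 b^*(u)=c^*_\up(u)\,c^*_\dn(\overline u),\qquad b_x^*=c^*_{x\up}c^*_{x\dn}.
\]

\begin{assumption}\label{asm}
The Hamiltonian is self-adjoint and has the form
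\begin{equation}\label{eq:general}
 H=\sum_{x,y}\big(K_{xy}\,c^*_{x\up}c_{y\up}
 +\overline{K_{xy}}\,c^*_{x\dn}c_{y\dn}\big)-\sum_j b^*(u_j)\,b(v_j)
\end{equation}
with a matrix $K$ and finitely many vectors $u_j,v_j\in\mathbb C^\Lambda$.
\end{assumption}

Since $b_x^*b_x=n_{x\up}n_{x\dn}$, this covers the Hubbard model with arbitrary
real hopping, arbitrary external potential and arbitrary on-site attractions
$U_x\ge0$. It also covers the projection of this model to a band, and pair
hopping terms.

\begin{theorem}\label{thm:finite}
Under Assumption~\ref{asm}, the lowest eigenvalue $E(N)$ of $H$ on $\cH_N$
satisfies
\[
 E(N+1)+E(N-1)\ge2E(N),\qquad 0<N<|\Lambda|.
\]
\end{theorem}

Now let $\Lambda=(\mathbb Z/L\mathbb Z)^d$ with $L$ even, and let $E(N)$ refer to
\begin{equation}\label{eq:hubbard}
 H=-\sum_{|x-y|=1}\sum_\sigma c^*_{x\sigma}c_{y\sigma}
 -U\sum_xn_{x\up}n_{x\dn}.
\end{equation}
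For $0\le\rho\le1$, the ground state energy density is
\[
 e(\rho)=\lim_{L\to\infty,\ N/|\Lambda|\to\rho}\frac{E(N)}{|\Lambda|}.
\]
The existence of this limit is standard and is recalled in
Section~\ref{sec:ground}.

\begin{theorem}\label{thm:main}
Let $d\ge1$ and $U>0$. Then $e$ is strictly convex on $[0,1]$. In particular,
for every $\mu\in\mathbb R$ the function $e(\rho)-2\mu\rho$ has a unique
minimizer, which depends continuously on $\mu$.
\end{theorem}

Let $\varsigma_x=\pm1$ distinguish the two sublattices of a bipartite graph. The
transformation $c_{x\dn}\mapsto\varsigma_xc^*_{x\dn}$ leaves a real bipartite
hopping invariant and changes the sign of
$(n_{x\up}-\frac12)(n_{x\dn}-\frac12)$. It maps $\cH_N$ to the half-filled
states with magnetization $N-|\Lambda|/2$. We therefore obtain the following.

\begin{corollary}
Consider the half-filled Hubbard model with real bipartite hopping and
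interaction $\sum_xU_x(n_{x\up}-\frac12)(n_{x\dn}-\frac12)$, $U_x\ge0$. Its
ground state energy is convex in the magnetization. On $\mathbb Z^d$, with
nearest neighbor hopping and $U_x=U>0$, the ground state energy density is
strictly convex in the magnetization density. Hence the latter is a continuous
function of the magnetic field, and vanishes at zero field.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} depends on the lattice. If the two sublattices have
different densities, the half-filled repulsive model is a ferrimagnet
\cite{Lieb}. The function $E(N)$ of the attractive model is then affine on a
macroscopic interval.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:main} is qualitative. It excludes a jump of the
density, but gives no upper bound on the compressibility. We make no claim
about positive temperature.
\end{remark}

{\em Notation}: We write $C$ for constants that do not depend on $\Lambda$. If an
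operator $S$ leaves $\cH_N$ invariant, $\|S\|_N$ is the norm of its
restriction.

\section{Stability of the pair polynomial}\label{sec:stable}

In this section we prove Theorem~\ref{thm:finite}, in a stronger form that is
needed later. Let $\mathcal F$ be the Fock space of one spin species, and let
$\Gamma(M)=\bigoplus_N\wedge^NM$ for a matrix $M$ on $\mathbb C^\Lambda$. As in
\cite{Lieb}, we identify a vector $\sum W_{IJ}\,e_I\otimes e_J$ in
$\bigoplus_N\cH_N$ with the number conserving operator $W$ on $\mathcal F$. Then
$A\otimes\overline A$ acts as $W\mapsto AWA^*$, and
\[
 b^*(u)b(v)=D\otimes\overline D,\qquad D=c^*(u)c(v).
\]
Up to a sign in each sector, the BCS state
$\exp(\sum\alpha_{xy}c^*_{x\up}c^*_{y\dn})|0\rangle$ corresponds to
$\Gamma(\alpha)$. We define the \emph{pair polynomial} of $W$ as
\[
 p_W(\alpha)=\tr W\,\Gamma(\alpha).
\]
In any orthonormal basis it is a linear combination of the minors of $\alpha$.

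We call $W$ \emph{stable} if $p_W$ either vanishes identically or has no zero
with $\im\alpha:=(\alpha-\alpha^*)/2i>0$. By Hurwitz's theorem, limits of stable
$W$ are stable. The identity is stable, since $p_1(\alpha)=\det(1+\alpha)$.

Let $\fA$ be the smallest closed set of operators that is closed under products
and under multiplication by positive numbers, and contains
\begin{enumerate}[label=(\alph*)]
\item $\Gamma(M)\otimes\overline{\Gamma(M)}$ for all invertible $M$,
\item $1+b^*(u)b(v)$ for all $u,v$ with $\|u\|\,\|v\|<1$.
\end{enumerate}
The set $\fA$ is closed under adjoints, and its elements map positive $W$ to
positive $W$. By the Trotter formula, $e^{-tH}\in\fA$ for $t\ge0$ and every $H$
of the form \eqref{eq:general}.

\begin{lemma}\label{lem:stable}
Every element of $\fA$ maps stable $W$ to stable $W$.
\end{lemma}

\begin{proof}
Let $p=p_W$ be stable and not identically zero. The operator in (a) replaces
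$p(\alpha)$ by $p(M^*\alpha M)$, and
$\im(M^*\alpha M)=M^*(\im\alpha)M$. This proves the claim for (a).

For (b) we may assume $v\ne0$. The matrices $M_\pm=1\pm|u\rangle\langle v|$ are
invertible and $\Gamma(M_\pm)=1\pm D$. The new polynomial is therefore
\[
 \tfrac12\big(p(\beta_+)+p(\beta_-)\big),\qquad\beta_\pm=M_\pm^*\alpha M_\pm .
\]
Fix $\alpha$ with $\im\alpha>0$. Then $\im\beta_\pm>0$, and $\beta_+$ and
$\beta_-$ have the same compression to $v^\perp$. Choose an orthonormal basis
whose first vector is parallel to $v$. Every minor is affine in the entry
$\beta_{11}$, with a coefficient that involves neither the first row nor the
first column. Hence
\[
 p(\beta_\pm+z|v\rangle\langle v|)=p(\beta_\pm)+zq
\]
with the same number $q$ for both signs. The left side does not vanish for
$\im z\ge0$. If $q\ne0$, it follows that $\im(p(\beta_\pm)/q)>0$, and thus
$p(\beta_+)+p(\beta_-)\neq0$.

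If $q=0$, consider all matrices $\beta$ with the given compression. On these,
$p$ does not depend on $\beta_{11}$. Whatever the other entries of the first row
and column are, we have $\im\beta>0$ once $\im\beta_{11}$ is large. So $p$ is a
polynomial without zeros in these entries, and hence constant. In particular,
$p(\beta_+)=p(\beta_-)\ne0$.
\end{proof}

\begin{lemma}\label{lem:concave}
For $S\in\fA$ we have $\|S\|_N^2\ge\|S\|_{N-1}\|S\|_{N+1}$.
\end{lemma}

\begin{proof}
Let $\Phi=SS^*\in\fA$, and let $1_N$ be the identity on
$\wedge^N\mathbb C^\Lambda$. By Lemma~\ref{lem:stable}, $\Phi^k(1)$ is stable
for every $k$. Taking $\alpha=z1$, we see that the real polynomial
\[
 \sum_Na_Nz^N,\qquad a_N=\langle1_N,\Phi^k1_N\rangle\ge0,
\]
vanishes identically or has only real zeros. Newton's inequalities give
$a_N^2\ge a_{N-1}a_{N+1}$.

Since $\Phi$ commutes with $W\mapsto W^*$, it has a top eigenvector $W$ in
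$\cH_N$ with $-1_N\le W\le1_N$. As $\Phi$ preserves positivity,
$\langle1_N+W,\Phi^k(1_N-W)\rangle\ge0$, which says that
$a_N\ge\langle W,\Phi^kW\rangle$. Thus $a_N^{1/k}\to\|S\|_N^2$ as $k\to\infty$,
and the claim follows.
\end{proof}

Theorem~\ref{thm:finite} is the case $S=e^{-H}$ of Lemma~\ref{lem:concave}.

\section{Sketch of the proof of Theorem~\ref{thm:main}}

Suppose that at some chemical potential there are ground states with densities
$\rho_-<\rho_+$. A small perturbation selects among them, and as long as the
perturbed evolution stays in $\fA$, Lemma~\ref{lem:concave} restricts the
outcome. We use two perturbations.

The first one is of mean-field type. With $B=\sum_xb_x$,
$q_x=\frac12(n_{x\up}+n_{x\dn}-1)$ and $h\in\mathbb R$, let
\begin{equation}\label{eq:Z}
 Z=\frac{B^*B+N_\up N_\dn}{|\Lambda|}+h\sum_x\varsigma_xq_x .
\end{equation}
If $u$ is a standard complex Gaussian vector, Wick's rule gives
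$\mathbb E\,b^*(u)b(u)=B^*B+N_\up N_\dn$. Hence $e^{sZ}\in\fA$ for $s\ge0$. The
term $N_\up N_\dn$ is strictly convex in the density. Lemma~\ref{lem:concave}
therefore forces the pair order parameter at intermediate densities to be larger
than in any mixture of the two extreme phases.

The second perturbation removes a particle and puts it back a short time later,
or adds one and takes it out again. It can be realized in $\fA$ with either
sign. In this way we can add to the energy any linear combination of
one-particle Green's functions (Section~\ref{sec:pert}). Because $U\ne0$, these
combinations include density-density attractions of arbitrarily long range
(Section~\ref{sec:jump}). Such an attraction selects precisely the mixtures of
the extreme phases, which gives a contradiction. At the particle-hole symmetric
point there are more competing states, and there we need the parameter $h$.

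\section{Useful properties of the ground states}\label{sec:ground}

From now on we fix $\mu$ and include the term $-\mu(N_\up+N_\dn)$ in the
Hamiltonian \eqref{eq:hubbard}. We write $E_N=E(N)-2\mu N$ for its lowest
eigenvalue on $\cH_N$, and $\cL=[H,\cdot\,]$. The derivation $\cL$ is also
defined on the local observables of the infinite lattice.

We call a state $\omega$ of the infinite system \emph{periodic} if it is even
and invariant under the translations that preserve
$\varsigma_x=(-1)^{x_1+\dots+x_d}$. Let $O_x$ be the translates of an even local
operator, possibly multiplied by $\varsigma_x$. We denote by
$\langle O_x\rangle_\omega$ the mean of $\omega(O_x)$ over the two sublattices,
and by $\overline O$ the average of $O_x$ over a torus or a cube. In a cube we
omit the terms that do not fit.

Let $\mathcal E(\omega)$ be the energy per site, $e_0$ its minimum over periodic
states, and $\cG$ the compact convex set of minimizers. An even state on a cube
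or torus of even side $\ell$ can be repeated periodically and then averaged over
translations. This gives a periodic state in which $\langle O_x\rangle$ equals
the original expectation of $\overline O$, up to $O(1/\ell)$. We refer to this
as \emph{tiling}. Together with the restriction of periodic states to cubes, it
shows that $\inf\spec H/|\Lambda|\to e_0$.

Let $\vec S_x$ be the spin at the site $x$, and let
\[
 \vec\eta_x=\Big(\varsigma_x\frac{b_x^*+b_x}2,\
 \varsigma_x\frac{b_x^*-b_x}{2i},\ q_x\Big)
\]
be the pseudospin. For periodic $\omega$ we define
\[
 \vec M=\langle\vec\eta_x\rangle_\omega,\qquad
 \vec m=\langle\varsigma_x\vec\eta_x\rangle_\omega,\qquad
 \rho=M_3+\tfrac12,\qquad
 \zeta=\zeta(\vec m)=m_1^2+m_2^2+hm_3 .
\]
Note that $m_1^2+m_2^2=|\langle b_x\rangle_\omega|^2$. Let
$\cK\subset\mathbb R^6$ be the compact set of all values of $(\vec M,\vec m)$ on
$\cG$.

\begin{lemma}\label{lem:states}
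\begin{enumerate}[label=(\roman*)]
\item Let $\omega$ be periodic with
$\langle n_{x\up}\rangle_\omega=\langle n_{x\dn}\rangle_\omega=\rho$, and let
$N/|\Lambda|\to\rho$. There are density matrices on $\cH_N$ in which the
expectations of $H/|\Lambda|$ and $Z/|\Lambda|$ tend to $\mathcal E(\omega)$ and
$\rho^2+\zeta$, respectively.
\item If $\omega\in\cG$, then $\omega(\cL O)=0$ for all even local $O$.
\item Let $O^1,\dots,O^k$ be self-adjoint families as above. Let $\varphi_n$ be
even states on growing cubes or tori, whose energy per site tends to $e_0$.
Along a subsequence there is a probability measure $\pi$ on
$\{(\langle O^1_x\rangle_\omega,\dots,\langle O^k_x\rangle_\omega):
\omega\in\cG\}$ such that
\[
 \varphi_n\big(p(\overline{O^1},\dots,\overline{O^k})\big)\to\int p\,d\pi
\]
for all polynomials $p$, in any ordering of the factors.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $\rho\in\{0,1\}$ any state in $\cH_N$ will do. Otherwise, cover all but
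a fraction of about $\delta$ of $\Lambda$ by cubes of even side $\ell$, and put
independent copies of the restriction of $\omega$ on them. By the law of large
numbers, the averages of $b_x$ and $n_{x\sigma}$ over the covered region have
vanishing variance. Now measure the two particle numbers of this region, which
does not change the expectation of its number conserving observables. With
probability tending to one, the missing particles fit into the uncovered sites,
and we place them there. The resulting errors per site are $O(\delta+1/\ell)$ as
$L\to\infty$. We then let $\delta\to0$ and $\ell\to\infty$.

(ii) We may assume $O=O^*$. The dynamics generated by the sum of the translates
of $O$ over one sublattice maps periodic states to periodic states. The
derivative of $\mathcal E$ along it is a nonzero multiple of $\omega(\cL O)$,
and it must vanish at a minimizer.

(iii) Add the energy density to the list, as $O^0$. The averages are uniformly
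bounded and their commutators tend to zero in norm. Along a subsequence, their
joint moments therefore converge to those of a compactly supported probability
measure $\pi$. Let $\xi$ be a point of its support. There are real polynomials
$p$ such that the normalized measure $p^2d\pi$ has its barycenter arbitrarily
close to $\xi$. With $A=p(\overline{O^0},\dots,\overline{O^k})$, tile the states
$\varphi_n(A^*\cdot A)/\varphi_n(A^*A)$. By compactness we obtain a periodic
state $\omega$ with $\langle O^i_x\rangle_\omega=\xi_i$ for all $i$. In
particular, $\xi_0\ge e_0$. Since $\int\xi_0\,d\pi=e_0$, we have $\xi_0=e_0$ on
the support, and thus $\omega\in\cG$.
\end{proof}

Part (i) and tiling show that $e(\rho)$ exists, and that
\begin{equation}\label{eq:erho}
 e(\rho)-2\mu\rho=\min\big\{\mathcal E(\omega):\omega\text{ periodic},\
 \langle n_{x\up}\rangle_\omega=\langle n_{x\dn}\rangle_\omega=\rho\big\}.
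\end{equation}
In particular, $e$ is convex and lower semicontinuous, and hence continuous.

\begin{lemma}\label{lem:symm}
\begin{enumerate}[label=(\roman*)]
\item $\langle\vec S_x\rangle_\omega=0$ for all $\omega\in\cG$.
\item If $\mu\ne-U/2$, then $M_1=M_2=0$ on $\cK$.
\item If $\mu=-U/2$, then $\cK$ is invariant under simultaneous rotations of
$\vec M$ and $\vec m$.
\item $\cK$ is invariant under the simultaneous change of sign of $M_1$, $M_2$
and $m_3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the Gaussian domination of \cite{KK}. For real $\theta$, the operator
\[
 H_\theta=H-U\theta(N_\up-N_\dn)+\tfrac12U\theta^2|\Lambda|
\]
is the sum of $\frac U2\sum_x(n_{x\up}-n_{x\dn}-\theta)^2$ and a real,
spin-independent one-body term that does not depend on $\theta$. In the Trotter
formula for $\tr e^{-\beta H_\theta}$, write the exponentials of the squares as
Gaussian Fourier integrals. The traces over the two spin species are then
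complex conjugates of each other, and $\theta$ enters only through a phase.
Hence $\tr e^{-\beta H_\theta}\le\tr e^{-\beta H}$, and
$\inf\spec H_\theta\ge\inf\spec H$. For periodic $\omega$ this gives
\[
 \mathcal E(\omega)\ge e_0+U\theta\langle n_{x\up}-n_{x\dn}\rangle_\omega
 -\tfrac12U\theta^2 .
\]
Since $\theta$ is arbitrary, $\langle S^3_x\rangle_\omega=0$ on $\cG$. The other
components vanish because $\cG$ is invariant under spin rotations.

(ii) The hopping terms cancel in
$\langle\cL(\varsigma_xb_x^*)\rangle_\omega$, and what remains is
$-(U+2\mu)\langle\varsigma_xb^*_x\rangle_\omega$. Now apply
Lemma~\ref{lem:states}(ii).

(iii) For $\mu=-U/2$, the Hamiltonian commutes with $\sum_x\vec\eta_x$
\cite{YZ}. The corresponding rotations preserve periodicity.

(iv) This is the effect of a translation by one lattice step.
\end{proof}

For the rest of the paper, $[\rho_-,\rho_+]$ is the range of $\rho$ on $\cG$,
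and we write $\rho_\pm=\rho_0\pm R$. The subsets of $\cG$ with densities
$\rho_\pm$ and $\rho_0$ are denoted by $\cG_\pm$ and $\cG_0$. By
\eqref{eq:erho} and Lemma~\ref{lem:symm}(i), $[\rho_-,\rho_+]$ is the set of
minimizers of $e(\rho)-2\mu\rho$. Theorem~\ref{thm:main} thus amounts to the
statement that $R=0$ for every $\mu$.

\section{Perturbation by Green's functions}\label{sec:pert}

We call the operators $c_{x\sigma}$ and $c^*_{x\sigma}$ \emph{letters}, and
their products \emph{words}. The length of a word $w$ is $|w|$. For a letter
$\mathsf c$, the commutator $\cL\mathsf c$ is a combination of words of length
at most three, and the moduli of the coefficients add up to at most some
$C_0=C_0(d,U,\mu)$. By the Leibniz rule, $\cL^k\mathsf c$ consists of words of
length at most $2k+1$, with coefficients of total modulus at most
$(2C_0)^kk!$. Let $\tau_0=1/(200C_0)$. For $|\tau|\le2\tau_0$ we obtain, both on
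the torus and on $\mathbb Z^d$,
\begin{equation}\label{eq:series}
 e^{-\tau\cL}\mathsf c=\sum_wF^\tau_{\mathsf c,w}\,w,\qquad
 \sum_w|F^\tau_{\mathsf c,w}|\,5^{|w|}\le10,\qquad
 \|e^{-\tau\cL}\mathsf c\|\le\tfrac32 .
\end{equation}

For $z\in\mathbb Z^d$ and $\omega\in\cG$ we define
\[
 G^-_{z,\tau}(\omega)=\re\sum_\sigma
 \big\langle c^*_{x\sigma}\,e^{-\tau\cL}c_{x+z,\sigma}\big\rangle_\omega ,
\]
and we define $G^+_{z,\tau}$ in the same way with $c$ and $c^*$ interchanged. A
function $V$ on $\cG$ is called \emph{accessible} if it is a uniform limit of
finite sums
\begin{equation}\label{eq:V}
 \sum_{j=1}^n\kappa_j\,G^{\iota_j}_{z_j,\tau_j},\qquad
 \iota_j\in\{+,-\},\quad\kappa_j\in\mathbb R,\quad\tau_j>0,\quad
 T:=\sum_j\tau_j\le\tau_0 .
\end{equation}

\begin{proposition}\label{prop:key}
For accessible $V$, $\lambda>0$ and $h\in\mathbb R$,
\begin{equation}\label{eq:key}
 \max_{\cG_0}\,(V+\lambda\zeta)\ \ge\ \lambda R^2+
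 \frac12\sum_\pm\Big(\min_{\cG_\pm}V+\lambda\max_{\cG_\pm}\zeta\Big).
\end{equation}
\end{proposition}

The inequality is preserved under uniform limits, so we may assume that $V$ is
given by \eqref{eq:V}. In the rest of this section, constants may depend on the
data in \eqref{eq:V} and on $\lambda$ and $h$.

\subsection{The transfer operator}

We add two copies of $\Lambda$ as reservoirs, with annihilation operators
$a_{x\sigma}$ and $a'_{x\sigma}$. Let $P$ be the projection onto the states in
which the first reservoir is empty and the second one is full. We identify its
range with the Fock space of the original system. For $\iota_j=-$ we set
\begin{equation}\label{eq:T}
 \cT_j=P\exp\Big(\kappa_j\sum_{x,\sigma}c^*_{x\sigma}a_{x+z_j,\sigma}\Big)\,
 e^{-\tau_jH}\exp\Big(\eps\sum_{x,\sigma}a^*_{x\sigma}c_{x\sigma}\Big)P .
\end{equation}
For $\iota_j=+$ we interchange $c$ with $c^*$, and replace $a$ and $a^*$ by
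$a'^*$ and $a'$. At $\eps=0$ we have $\cT_j=e^{-\tau_jH}$. Finally, let
\[
 S=S(\eps,s)=e^{sZ}\,\cT_1\cdots\cT_n,\qquad\eps,s\ge0 .
\]

On the enlarged lattice, the two outer exponentials in \eqref{eq:T} are of type
(a), for either sign of $\kappa_j$. Moreover,
\[
 P=\lim_{t\downarrow0}t^{2|\Lambda|}\,\Gamma(M_t)\otimes\Gamma(M_t),\qquad
 M_t=1\oplus t\oplus t^{-1}.
\]
Hence $S\in\fA$ on the enlarged lattice. Its norm in the sector with
$N+|\Lambda|$ pairs is the norm $\|S\|_N$ in the original system.

Let $t_j=\tau_1+\dots+\tau_j$, and define
\[
 \cO_0=\sum_{j}\kappa_j\sum_{x,\sigma}
 \big(e^{-t_{j-1}\cL}c^*_{x\sigma}\big)
 \big(e^{-t_j\cL}c_{x+z_j,\sigma}\big),
\]
with $c$ and $c^*$ interchanged in the terms with $\iota_j=+$. The following
lemma is proved in the appendix.

\begin{lemma}\label{lem:conj}
There is an $\eps_0>0$, independent of $\Lambda$, such that for
$0\le\eps,s\le\eps_0$ the operator $S$ is invertible, and
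$\cO=(\partial_\eps S)S^{-1}$ and $S$ satisfy
\[
 \|\cO-\cO_0\|\le C(\eps+s)|\Lambda|,\qquad
 \|e^{TH}S\|\le e^{C(\eps+s)|\Lambda|}.
\]
\end{lemma}

By Lemmas~\ref{lem:concave} and \ref{lem:conj}, the function
$g_N(\eps,s)=\log\|S\|_N$ is finite and concave in $N$. Choose $N_\pm$ of equal
parity with $N_\pm/|\Lambda|\to\rho_\pm$, and let $N_0=(N_++N_-)/2$. Then
\begin{equation}\label{eq:conc}
 2g_{N_0}\ge g_{N_+}+g_{N_-}.
\end{equation}
By Lemma~\ref{lem:states}(i), $E_N/|\Lambda|\to e_0$ for all three values of
$N$.

Let $\Psi=\Psi(\eps,s)\in\cH_N$ be a normalized top eigenvector of $SS^*$. The
function $g_N$ is Lipschitz continuous. Along any line in the $(\eps,s)$-plane,
first order perturbation theory gives, almost everywhere,
\begin{equation}\label{eq:HF}
 dg_N=\re\langle\Psi,\cO\Psi\rangle\,d\eps+\langle\Psi,Z\Psi\rangle\,ds .
\end{equation}
In particular, $g_N\ge-TE_N-C(\eps+s)|\Lambda|$. We can write
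$\Psi=e^{-g_N}S\Psi'$ with a unit vector $\Psi'$. By Jensen's inequality and
Lemma~\ref{lem:conj},
\begin{equation}\label{eq:near}
 T\langle\Psi,H\Psi\rangle\le\log\|e^{TH}\Psi\|
 \le TE_N+C(\eps+s)|\Lambda| .
\end{equation}
Thus Lemma~\ref{lem:states}(iii) applies to $\Psi$ along any sequence with
$L\to\infty$ and $\eps,s\to0$. Since the particle numbers are fixed, the
limiting measure is carried by states in $\cG_0$ if $N=N_0$, and by states in
$\cG_\pm$ if $N=N_\pm$.

The operator $Z/|\Lambda|$ is a polynomial in averages of local operators, and
its value at $\omega\in\cG$ is $\rho^2+\zeta$. By truncating the exponential
series, we can approximate $\cO_0/|\Lambda|$ in norm by averages of local
operators, uniformly in $\Lambda$. By Lemma~\ref{lem:states}(ii), all powers of
$\cL$ in $\cO_0$ can be moved to the second factor when we evaluate it in
$\omega\in\cG$. The real part of the resulting value is $V(\omega)$.

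Below, $o(1)$ denotes terms that vanish if first $L\to\infty$ and then
$\eps\to0$.

\subsection{Upper bound at the intermediate density}

We integrate \eqref{eq:HF} along the straight line from $(0,0)$ to
$(\eps,\lambda\eps)$. By the preceding observations and Lemma~\ref{lem:conj},
\begin{equation}\label{eq:upper}
 \frac{g_{N_0}(\eps,\lambda\eps)}{|\Lambda|}\le-Te_0
 +\eps\Big(\lambda\rho_0^2+\max_{\cG_0}(V+\lambda\zeta)+o(1)\Big).
\end{equation}

\subsection{Lower bound at the extreme densities}

For Hermitian matrices one has $\|e^Ae^{A'}\|\ge\|e^{A+A'}\|$
\cite[Sec.~IX.3]{Bh}. Hence $g_N(0,s)$ is at least the largest eigenvalue of
$sZ-TH$ on $\cH_N$. We bound this eigenvalue from below by
Lemma~\ref{lem:states}(i), applied to a maximizer of $\zeta$ in $\cG_\pm$. We
then integrate \eqref{eq:HF} from $(0,\lambda\eps)$ to $(\eps,\lambda\eps)$.
This gives
\begin{equation}\label{eq:lower}
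 \frac{g_{N_\pm}(\eps,\lambda\eps)}{|\Lambda|}\ge-Te_0
 +\eps\Big(\lambda\rho_\pm^2+\lambda\max_{\cG_\pm}\zeta
 +\min_{\cG_\pm}V-o(1)\Big).
\end{equation}
Since $\frac12(\rho_+^2+\rho_-^2)=\rho_0^2+R^2$, the bounds \eqref{eq:conc},
\eqref{eq:upper} and \eqref{eq:lower} imply \eqref{eq:key}. This completes the
proof of Proposition~\ref{prop:key}.

\section{Exclusion of a density jump}\label{sec:jump}

\subsection{Density correlations are accessible}

Let $C_\ell$ be a cube of even side $\ell$. With averages taken over $C_\ell$,
and with $\eta^-_x=\varsigma_xb_x$ and $S_x^+=c^*_{x\up}c_{x\dn}=(S^-_x)^*$, we
define
\[
 Q_\ell=\tfrac12\big(\overline{n_\up}^{\,2}+\overline{n_\dn}^{\,2}\big)
 +\tfrac12\big\{\overline{S^+},\overline{S^-}\big\}
 +\big(\overline{\eta^-}\big)^*\,\overline{\eta^-}.
\]

\begin{lemma}\label{lem:access}
There are accessible functions $V_\ell$ with
$|V_\ell(\omega)-\omega(Q_\ell)|\le C/\ell$ for all $\omega\in\cG$.
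\end{lemma}

\begin{proof}
The functions $G^\pm_{z,\tau}(\omega)$ are analytic in $\tau$ near zero,
uniformly in $\omega$. Their derivatives at $\tau=0$ are uniform limits of
finite differences, which can be formed with arbitrarily small positive times.
Hence every real linear combination of the functions
\begin{equation}\label{eq:moments}
 \re\sum_\sigma\langle c^*_{x\sigma}\,\cL^kc_{x+z,\sigma}\rangle_\omega,\qquad
 \re\sum_\sigma\langle c_{x\sigma}\,\cL^kc^*_{x+z,\sigma}\rangle_\omega
 \qquad(k\ge0,\ z\in\mathbb Z^d)
\end{equation}
is accessible.

Let $o_{x\sigma}=c_{x\sigma}n_{x,-\sigma}$. The equation of motion reads
\[
 U\,o_{x\sigma}=\cL c_{x\sigma}-\mu c_{x\sigma}-\sum_{|y-x|=1}c_{y\sigma}.
\]
By Lemma~\ref{lem:states}(ii), we can move $\cL$ from one factor of an even
product to the other, at the price of a sign. Since $U\ne0$, it follows that
\begin{equation}\label{eq:oo}
 \re\sum_\sigma
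 \big\langle\{\cL^ro_{x+z,\sigma},\,o^*_{x\sigma}\}\big\rangle_\omega
\end{equation}
is a real linear combination of the functions \eqref{eq:moments}, for all $r$
and $z$.

We compute the anticommutator for $y=x+z\ne x$ and $r=\sum_i|z_i|$. Expand
$\cL^ro_{y\up}$ in words, all of which have odd length. Those without a letter
at $x$ anticommute with $o^*_{x\up}$. A letter can reach $x$ only if all $r$
commutators are hopping steps which move the same letter along a shortest path.
Each step contributes a factor $+1$ for an annihilation operator and $-1$ for a
creation operator. If $\nu_z>0$ is the number of shortest paths, we thus obtain
\begin{align*}
 \{\cL^ro_{y\up},o^*_{x\up}\}
 &=\nu_z\big\{c_{x\up}n_{y\dn}+c_{y\up}c^*_{y\dn}c_{x\dn}
 +(-1)^rc_{y\up}c^*_{x\dn}c_{y\dn},\ c^*_{x\up}n_{x\dn}\big\}\\
 &=\nu_z\big(n_{x\dn}n_{y\dn}+S^+_xS^-_y
 +\varsigma_x\varsigma_y\,b^*_xb_y\big).
\end{align*}
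The formula for $\sigma={\dn}$ follows by exchanging the spins.

Now divide \eqref{eq:oo} by $2\nu_z\ell^{2d}$ and sum over all ordered pairs of
distinct sites in $C_\ell$, with $z$ their difference. We call the result
$V_\ell$. Up to the missing diagonal terms, which are $O(\ell^{-d})$, it is the
mean of the expectations of $Q_\ell$ and of its translate by one lattice step.
These two operators differ by $O(1/\ell)$ in norm.
\end{proof}

\subsection{Conclusion (Proof of Theorem~\ref{thm:main})}

Assume that $R>0$, and define
\[
 f(\vec M)=M_1^2+M_2^2+\big(M_3+\tfrac12-\rho_0\big)^2 .
\]
We claim that $f\le R^2$ on $\cK$. For $\mu\ne-U/2$ this follows from
Lemma~\ref{lem:symm}(ii). For $\mu=-U/2$, Lemma~\ref{lem:symm}(iii) shows that
$\rho_0=\frac12$ and $R=\max_\cK|\vec M|$, so that $f=|\vec M|^2\le R^2$. Let
\[
 \cK_*=\{(\vec M,\vec m)\in\cK:\ f(\vec M)=R^2\},\qquad
 \zeta_\pm=\max_{\cG_\pm}\zeta .
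\]

We apply Proposition~\ref{prop:key} to $V_\ell$. On $\cG_\pm$ we have
$\omega(Q_\ell)\ge\rho_\pm^2$, by the Cauchy--Schwarz inequality. Hence there
are states $\omega_\ell\in\cG_0$ with
\[
 \omega_\ell(Q_\ell)+\lambda\zeta(\omega_\ell)\ge
 \rho_0^2+R^2+\lambda\Big(R^2+\frac{\zeta_++\zeta_-}2\Big)-\frac C\ell .
\]
The restriction of $\omega_\ell$ to $C_\ell$ has energy per site
$e_0+O(1/\ell)$. We can therefore apply Lemma~\ref{lem:states}(iii) to the
components of $\vec\eta_x$, $\varsigma_x\vec\eta_x$ and $\vec S_x$. By
Lemma~\ref{lem:symm}(i), the spin vanishes on the support of the limiting
measure. We obtain a probability measure $\pi_\lambda$ on $\cK$ with
$\int\rho\,d\pi_\lambda=\rho_0$. Along the subsequence,
$\omega_\ell(Q_\ell)\to\rho_0^2+\int f\,d\pi_\lambda$ and
$\vec m(\omega_\ell)\to\int\vec m\,d\pi_\lambda$. Consequently,
\[
 \zeta\Big(\int\vec m\,d\pi_\lambda\Big)\ge R^2+\frac{\zeta_++\zeta_-}2
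 +\frac1\lambda\int(R^2-f)\,d\pi_\lambda .
\]
The left side is bounded and the last term is non-negative. Letting
$\lambda\to0$ along a subsequence, we find a probability measure $\pi$ on
$\cK_*$ with
\begin{equation}\label{eq:final}
 \int\rho\,d\pi=\rho_0,\qquad
 \zeta\Big(\int\vec m\,d\pi\Big)\ge R^2+\frac{\zeta_++\zeta_-}2 .
\end{equation}
Such a measure exists for every $h$. We now choose $h$ so that
\eqref{eq:final} is impossible.

If $\mu\ne-U/2$, we take $h=0$. On $\cK_*$ the density equals $\rho_+$ or
$\rho_-$, and $\pi$ gives weight $\frac12$ to each of these values. Since
$\zeta$ is convex,
\[
 \zeta\Big(\int\vec m\,d\pi\Big)\le\int\zeta\,d\pi
 \le\frac{\zeta_++\zeta_-}2 ,
\]
which contradicts \eqref{eq:final}.

If $\mu=-U/2$, let $(\vec M,\vec m)$ be a point of $\cK_*$ at which $|\vec m|$
takes its largest value $m_*$. Let $m_\parallel=\vec m\cdot\vec M/R$, and take
$h=2m_\parallel$. We can rotate this point so that $\vec M=(0,0,\pm R)$, and
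then change the sign of $m_3$ if necessary, by
Lemma~\ref{lem:symm}(iii) and (iv). For both signs this gives a point of $\cK$
with density $\rho_\pm$, with $m_3=m_\parallel$ and with $|\vec m|=m_*$. Hence
\[
 \zeta_\pm\ge m_*^2-m_\parallel^2+2m_\parallel^2=m_*^2+m_\parallel^2 .
\]
On the other hand, every vector with $|\vec m|\le m_*$ satisfies
\[
 \zeta(\vec m)\le m_*^2-m_3^2+2m_\parallel m_3\le m_*^2+m_\parallel^2 .
\]
This applies to $\int\vec m\,d\pi$, and again contradicts \eqref{eq:final}.

We conclude that $R=0$ for every $\mu$. Thus $e$ has no affine piece and is
strictly convex. The unique minimizer of $e(\rho)-2\mu\rho$ is continuous in
$\mu$ by compactness. This completes the proof of Theorem~\ref{thm:main}.

\appendix

\section{Appendix: Proof of Lemma~\ref{lem:conj}}

For an invertible operator $Q$, let $\gamma(Q)$ be the family of all operators
$Q\mathsf cQ^{-1}$, where $\mathsf c$ runs over the letters. For such a family,
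$|\gamma|$ denotes the largest norm of a member. The family
$\gamma(Qe^{-\tau H})$ is obtained by substituting $\gamma(Q)$ for the letters
in the series \eqref{eq:series}. This substitution is Lipschitz continuous on
$\{|\gamma|\le4\}$, with a constant independent of $\Lambda$.

The commutator $[Z,\mathsf c]$ is also a combination of words of length at most
three, with coefficients of bounded total modulus. Conjugation with $e^{sZ}$ is
therefore given by a series of the same kind. For small $s$ we obtain
\begin{equation}\label{eq:Zconj}
 |\gamma(Qe^{sZ})-\gamma(Q)|\le Cs\qquad\text{if }|\gamma(Q)|\le2 .
\end{equation}

\emph{Step 1: Identities for a single factor.} Consider one of the operators
\eqref{eq:T}. We drop the index $j$ and write $\cT=PX_1YX_2P$, where
$Y=e^{-\tau H}$ and $X_1,X_2$ are the two other exponentials. The case
$\iota=+$ is identical, since the substitution that defines it preserves the
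anticommutation relations and the property $aP=0$. Suppressing the spin index,
we have
\begin{align*}
 X_1c_x&=(c_x-\kappa a_{x+z})X_1, &
 X_1a^*_{x+z}&=(a^*_{x+z}+\kappa c^*_x)X_1,\\
 X_2c_x^*&=(c^*_x+\eps a^*_x)X_2, & a_xX_2&=X_2(a_x+\eps c_x).
\end{align*}
Moreover, $X_1$ commutes with $c^*$ and $a$, the operator $X_2$ commutes with
$c$ and $a^*$, and $Y$ commutes with $a$ and $a^*$. Using $Pa^*=0$ we find
\begin{equation}\label{eq:der}
 \partial_\eps\cT=\kappa\sum_{x,\sigma}c^*_{x\sigma}\,\cT\,c_{x+z,\sigma}
\end{equation}
and
\begin{equation}\label{eq:move}
 \cT c_x=PX_1\big(e^{-\tau\cL}c_x\big)YX_2P,\qquad
 \cT c^*_x=PX_1\big(e^{-\tau\cL}c^*_x\big)YX_2P+\eps\kappa\,c^*_{x-z}\cT .
\end{equation}
For a word $w$, commute $X_1$ through $w$ and then move all operators $a$ to
the right. This gives
\begin{equation}\label{eq:word}
 PX_1\,w\,YX_2P=w\,\cT+\sum_{I\ne\emptyset}\pm(\eps\kappa)^{|I|}\,
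 w_{I^c}\,\cT\,\widetilde w_I .
\end{equation}
Here $I$ runs over the nonempty sets of positions of annihilation operators in
$w$. The word $w_{I^c}$ consists of the remaining letters, and $\widetilde w_I$
consists of the letters in $I$, translated by $z$.

\emph{Step 2: Bounds for a single factor.} Let $Q$ be invertible with
$|\gamma(Q)|\le2$ and $|\gamma(QY)|\le2$. Suppose that $\cT$ is invertible, that
$|\gamma(Q\cT)|\le3$, and that $3|\kappa|\eps\le1$. Insert \eqref{eq:series} and
\eqref{eq:word} into \eqref{eq:move}, and multiply by $Q$ from the left and by
$(Q\cT)^{-1}$ from the right. The terms $w\cT$ add up to $\gamma(QY)$, and hence
\begin{equation}\label{eq:step}
 |\gamma(Q\cT)-\gamma(QY)|\le2|\kappa|\eps+\max_{\mathsf c}\sum_w
 |F^\tau_{\mathsf c,w}|\Big((2+3|\kappa|\eps)^{|w|}-2^{|w|}\Big)\le C\eps .
\end{equation}
Choose $\eps_0$ so small that $C\eps_0\le\frac12$. Then \eqref{eq:step} improves
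the assumed bound to $|\gamma(Q\cT)|\le\frac52$. The assumed bound holds at
$\eps=0$. By continuity, \eqref{eq:step} therefore holds on every interval
$[0,\eps]\subset[0,\eps_0]$ on which $\cT$ is invertible.

For $Q=1$, this and \eqref{eq:der} show that
$\|(\partial_\eps\cT)\cT^{-1}\|\le C|\Lambda|$ on such an interval. By
Gr\"onwall's inequality, $\cT^{-1}$ stays bounded there. Hence $\cT$ is
invertible on all of $[0,\eps_0]$, and \eqref{eq:step} holds there for every $Q$
as above.

\emph{Step 3: The product.} For $t\in\{0,T\}$, let
$Q_j=e^{tH}e^{sZ}\cT_1\cdots\cT_j$. After decreasing $\eps_0$ we have
\begin{equation}\label{eq:ind}
 \big|\gamma(Q_j)-\gamma(e^{(t-t_j)H})\big|\le C(\eps+s),\qquad0\le j\le n .
\end{equation}
For $j=0$ this is \eqref{eq:Zconj}. The induction step follows from the
Lipschitz continuity of the substitution in \eqref{eq:series} and from
\eqref{eq:step}. The hypotheses of the latter are satisfied because
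$|\gamma(e^{(t-t_j)H})|\le\frac32$.

By \eqref{eq:der},
\[
 e^{tH}\cO e^{-tH}=\sum_j\kappa_j\sum_{x,\sigma}
 \big(Q_{j-1}c^*_{x\sigma}Q_{j-1}^{-1}\big)
 \big(Q_jc_{x+z_j,\sigma}Q_j^{-1}\big),
\]
with $c$ and $c^*$ interchanged in the terms with $\iota_j=+$. For $t=0$,
\eqref{eq:ind} gives the first bound of the lemma. For $t=T$ it gives
$\|e^{TH}\cO e^{-TH}\|\le C|\Lambda|$. By \eqref{eq:series} we also have
$\|e^{TH}Ze^{-TH}\|\le C|\Lambda|$. Since $e^{TH}S(0,0)=1$, the second bound
follows from Gr\"onwall's inequality, applied first in $s$ and then in $\eps$.
\qed

\end{document}
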